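# Global well-posedness of the KdV equation on the line with space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on $\mathbb R$, forced by additive space-time white noise, has a global strong solution for every initial datum in $L^2(\mathbb R)$. A spatial white noise may be added to the datum. The solution is pathwise unique among solutions with sub-Gaussian one-time marginals, depends continuously on the datum, and is the limit of periodic approximations.

## 1. Introduction

Let $W$ be a cylindrical Wiener process on $L^2(\mathbb R)$, relative to a filtration $(\mathcal F_t)$ satisfying the usual conditions. We study real solutions of
$$dq=\big(-q'''+3(q^2)'\big)\,dt+\sigma\,dW,\qquad x\in\mathbb R.\tag{1}$$
For $\sigma,t>0$ the solution does not decay at infinity and is too rough to be squared.

### Previous results

On the line, de Bouard, Debussche and Tsutsumi [DDT] treated a noise $\Phi\,dW$ with $\Phi$ Hilbert–Schmidt from $L^2$ to $H^s\cap\dot H^{-3/8}$. They proved local well-posedness for $s>-5/8$ and global well-posedness for $s=0$. Their local result covers white noise multiplied by a decaying function. Chen and Gu [CG] and Greco, Oh and Tsugawa [GOT] removed the $\dot H^{-3/8}$ condition for $s\ge0$. None of this applies to $\Phi=\mathrm{Id}$, which is not Hilbert–Schmidt into any $H^s(\mathbb R)$.

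On the torus, Oh [Oh] proved local well-posedness of (1). Oh, Quastel and Sosoe [OQS] obtained global solutions for zero or white-noise data, and for $L^2$ data plus white noise of positive variance.

For $\sigma=0$ on the line, Killip, Murphy and Vişan [KMV] constructed the white-noise dynamics, which was recently shown to be mixing [Mix]. Their construction uses commuting flows, which the forcing destroys. Uniqueness is known for bounded solutions [CKV] and for Green solutions in $H^{-1}(\mathbb R)$ [Ou]. Neither class contains white noise.

To my knowledge, neither existence nor uniqueness was known for (1) with $\sigma>0$, even locally in time. A remark in [CG] notes that the problem is open.

### The result

Solutions are defined in Section 2, by requiring Itô's formula to hold for local Gardner transforms. We call a process $q$ **sub-Gaussian** if for every $T$ there is $A\geq 1$ such that
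$$\mathbb E\,e^{\langle q(t),\psi\rangle}\le A\,e^{A\|\psi\|_{L^2}^2}\qquad(0\le t\le T,\ \psi\in C_c^\infty).\tag{2}$$

**Theorem 1.** Let $\sigma,a\ge0$ and $v\in L^2(\mathbb R)$. Let $\xi$ be an $\mathcal F_0$-measurable spatial white noise, and put $q_0=v+\sqrt a\,\xi$.

**(a) Existence.** Equation (1) has a global sub-Gaussian solution with $q(0)=q_0$, adapted to the filtration generated by $q_0$ and $W$. It has a spatial primitive in $C([0,\infty);C^\beta_{\rm loc})$ for every $\beta<1/2$. If $v=0$, then $q(t)$ is white noise of variance $a+\sigma^2t$.

**(b) Uniqueness.** Two sub-Gaussian solutions with the same filtration, noise and initial value are indistinguishable.

**(c) Approximation and continuity.** The periodic approximations $q^n$ of Section 2 converge to $q$ in probability in $C([0,\infty);H^{-3/4}_{\rm loc})$. In the same topology, $q$ depends continuously on $v\in L^2$.

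**(d) The equation.** Let $\varphi\in C_c^\infty$ have integral one, and put $q_\delta=\delta^{-1}\varphi(\cdot/\delta)*q$. For every $\psi\in C_c^\infty$,
$$\langle q(t)-q_0-\sigma W(t),\psi\rangle=\int_0^t\langle q,\psi'''\rangle\,ds-3\lim_{\delta\to0}\int_0^t\langle q_\delta^2,\psi'\rangle\,ds.$$
The limit is in probability, locally uniformly in $t$.

The case $a=0$ allows every deterministic $L^2$ datum, which [OQS] does not cover even on the torus. For $\sigma=0$, part (c) gives the infinite-volume limit of the periodic white-noise dynamics. I do not identify this limit with the flow of [KMV], and I do not claim uniqueness outside the class (2).

### The method

Our treatment of high–low interactions has some resemblance to that of Chen and Gu [CG], who follow Guo [Guo]. There the low-frequency factor is bounded in physical space, with the supremum in time taken first, and Kato smoothing is applied to the high-frequency factor. This requires no homogeneous Sobolev norm, and it is compatible with noise kernels in $L^\infty_xL^2_y$.

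The Gardner transform turns (1) into an equation whose noise has such a kernel. The $L^2_xL^\infty_t$ norm of [CG] is infinite here. We use a pointwise square-function bound, uniform in time, on a window of length $R$ (Section 4). Together with Kato smoothing, this gives a Lipschitz estimate for differences (Section 3).

The growth rate in that estimate is $O(\log R)$, while the error entering the window is a negative power of $R$. The error wins for a fixed short time, as in Yudovich's argument and Bourgain's work on NLS in infinite volume [Bo]. The a priori bound (2) comes from hypercontractivity.

Comparing non-decaying solutions in a weak norm after a nonlinear change of unknown is an idea from [CKV]. Modified energies for differences of mKdV solutions appear in [MPV], and norms built from resolvents appear in [KVZ].

## 2. Solutions and approximations

### The local Gardner transform

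Fix a bounded interval $J=(x_-,x_+)$, a number $\kappa>0$, and $0\le\phi\in C_c^\infty(J)$ with $\int\phi=1$. Consider
$$\mathcal Mr=r'+2\kappa r+r^2,\qquad \mathcal M:\{r\in L^2(J):\langle r,\phi\rangle=0\}\to H^{-1}(J).$$
This map is injective. Indeed, the difference of two preimages solves a homogeneous first-order linear equation, so it is a multiple of a positive function.

Put $e_r(x)=\exp\big(-2\int_{x_-}^x(\kappa+r)\big)$. The derivative of $\mathcal M$ is $D_r=\partial+2\kappa+2r=e_r\partial e_r^{-1}$. It has a bounded inverse $G_r$, with kernel
$$G_r(x,y)=\frac{e_r(x)}{e_r(y)}\left(1_{y<x}-\frac{\int_y^{x_+}e_r\phi}{\int_Je_r\phi}\right).\tag{3}$$
Thus $\mathcal M$ is a diffeomorphism onto an open set $\mathcal U$. The first two derivatives of its inverse are $h\mapsto G_rh$ and $h\mapsto-2G_r[(G_rh)^2]$.

If $B'=\mathcal Mr$, then $(r-B)'=-2\kappa r-r^2\in L^1$. The embedding $H^{1/4}\subset L^4$ and the compact embedding $W^{1,1}\subset L^2$ therefore give two facts:

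- $\mathcal M^{-1}$ is continuous from $\mathcal U\cap H^{-3/4}(J)$ to $L^4(J)$.
- $\mathcal M$ maps closed bounded sets to closed subsets of $H^{-1}(J)$.

Let $f(r)=6\kappa r^2+2r^3$. For smooth $r$ and $q=\mathcal Mr$, Gardner's identity reads
$$-q'''+3(q^2)'=D_r\big(-r'''+f(r)'\big).\tag{4}$$
Define
$$\mathcal A(r)=-r'''+f(r)'-m_re_r,\qquad m_r=\frac{\langle-r'''+f(r)',\phi\rangle}{\langle e_r,\phi\rangle},\qquad k_r(x)=\int_JG_r(x,y)^2dy.$$
By (4), smooth solutions of KdV satisfy $\partial_tr=\mathcal A(r)$. By Itô's formula in $H^{-1}(J)$, the equation $dq=\sigma\,dW$ gives $dr=-\sigma^2G_rk_r\,dt+\sigma G_r\,dW$.

**Definition 2.** A *solution* of (1) is an adapted process with paths in $C([0,\infty);H^{-3/4}_{\rm loc})$ with the following property. For every $(J,\kappa,\phi)$, the process $r=\mathcal M^{-1}(q|_J)$ satisfies
$$dr=\big(\mathcal A(r)-\sigma^2G_rk_r\big)dt+\sigma G_r\,dW\quad\text{in }\mathcal D'(J)\tag{5}$$
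before the first time at which $q|_J\notin\mathcal U$.

This is a local stochastic analogue of the Green solutions of [KMV].

### Periodic approximations

We use two known results on $\mathbb T_n=\mathbb R/2n\mathbb Z$.

- The smooth KdV flow extends to a jointly continuous flow on $H^{-3/4}(\mathbb T_n)$ [KT].
- This flow preserves the white-noise measure $\mu_a$ of every variance $a$ [QV, KMV].

Let $b(0)=0$. Let $\dot b=0$ on the first half of each interval $[j/n,(j+1)/n]$, and $\dot b=2$ on the second half. Thus $t-1/n\le b(t)\le t$.

Periodize the restrictions of $q_0$ and $W$ to $(-n,n)$, obtaining $q^n(0)$ and $W^n$. On the first halves, let $q^n$ follow KdV at double speed. On the second halves, let $dq^n=\sigma\,dW^n(b(t))$. Then $q^n(t)$ is $\mathcal F_{b(t)}$-measurable. For $J\Subset(-n,n)$, its Gardner transform satisfies
$$dr=(2-\dot b)\mathcal A(r)\,dt-\dot b\,\sigma^2G_rk_r\,dt+\sigma G_r\,dW(b(t))\tag{6}$$
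before the exit time from $\mathcal U$. On the KdV steps this follows by approximation with smooth solutions. On the noise steps it is Itô's formula.

**Lemma 3.** For $\psi\in C_c^\infty(-n,n)$,
$$\mathbb E\,e^{\langle q^n(t),\psi\rangle}\le\exp\Big(\tfrac12\|v\|_{L^2}^2+\tfrac12(1+a+\sigma^2t)\|\psi\|_{L^2}^2\Big).$$
If $v=0$, then $q^n(t)$ has law $\mu_{a_t}$, where $a_t=a+\sigma^2b(t)$.

*Proof.* The last statement follows from invariance. For the first, suppose that $a>0$, and let $\mathsf d_t$ be the density of the law of $q^n(t)$ with respect to $\mu_{a_t}$. The Cameron–Martin formula gives $\|\mathsf d_0\|_{L^{1+a}(\mu_a)}\le e^{\|v\|^2/2}$.

The quantity $\|\mathsf d_t\|_{L^{1+a_t}(\mu_{a_t})}$ is constant on the KdV steps, by invariance. Within a noise step, $\mathsf d_t$ is obtained from $\mathsf d_s$ by the Ornstein–Uhlenbeck operator with correlation $\sqrt{a_s/a_t}$. Nelson's theorem [Ne] says that the operator with correlation $c$ is a contraction from $L^{p_1}$ to $L^{p_2}$ when $c^2\le(p_1-1)/(p_2-1)$. Hence the quantity does not increase.

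Hölder's inequality with exponents $1+a_t$ and $(1+a_t)/a_t$ now proves the bound. For $a=0$, let $a\downarrow0$ and use continuity of the flow and Fatou's lemma. ∎

## 3. An energy estimate for differences

The letters $K,L,M,\lambda$ range over $\{1,2,4,\dots\}$. Fix an even smooth cutoff $\chi$, equal to one on $[-1,1]$ and supported in $[-2,2]$. Let $S_K$ be the Fourier multiplier with symbol $\chi(\cdot/K)$. Put $P_1=S_1$ and $P_K=S_K-S_{K/2}$, and write $w_K=P_Kw$. Set
$$\rho(x)=\langle x\rangle^{-1/8},\qquad \|w\|_s^2=\|\rho^{1/2}w\|_{H^s}^2\approx\sum_KK^{2s}\int\rho\,|w_K|^2.$$
See [ET, §4.2] for this equivalence. For a kernel, $\|\cdot\|_0$ denotes the norm of $L^2(\rho\,dx;L^2_y)$. Define
$$\|u\|_X=\|u\|_\infty+\sup_x\Big(\int\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dy\Big)^{1/2}.$$
The difference characterization of $H^{1/2}$ and duality give
$$\|uw\|_{-1/2}\lesssim\|u\|_X\|w\|_{-1/2}.\tag{7}$$
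When $\kappa=1$, we have $f(r_1)-f(r_2)=V(r_1,r_2)(r_1-r_2)$, where
$$V(r_1,r_2)=6(r_1+r_2)+2(r_1^2+r_1r_2+r_2^2).$$

**Proposition 4.** There is an absolute constant $\epsilon_0>0$ with the following property. Let $u$ and $z$ be Itô processes in $L^2(\mathbb R;\mathbb R^2)$ and $L^2(\mathbb R)$, with Fourier support in a fixed compact set. Suppose that $z(0)=0$ and that, before a stopping time $\tau$,
$$du=(-u'''+F)\,dt+\Gamma\,dW,\qquad dz=\big(-z'''+(V(u)z)'+h_1+h_2\big)dt+\Sigma\,dW.$$
Suppose also that, before $\tau$ and for some constants $C_0,\eta>0$,
$$\|u\|_X\le\epsilon_0,\qquad\sup_KK^{-1}\|S_KF\|_\infty+\|\Gamma\|_{L^\infty_xL^2_y}\le C_0,\tag{8}$$
$$\|h_1\|_0^2+\|\Sigma\|_0^2\le C_0(\|z\|_{-1}^2+\eta),\qquad\|z\|_{1/2}\|h_2\|_{-3/2}\le C_0\eta.\tag{9}$$
Then $\mathbb E\|z(t\wedge\tau)\|_{-1}^2\le Ce^{Ct}\eta$, where $C$ depends only on $C_0$.

The Fourier support assumption serves only to justify the calculations.

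*Proof.* **Step 1: the energy.** Define
$$T_\lambda^+=\lambda^{3/2}(\lambda^2-\partial^2)^{-1},\qquad T_\lambda^-=\lambda^{1/2}\partial(\lambda^2-\partial^2)^{-1}.$$
We write $g=T^\pm_\lambda z$, suppressing the indices. Put $\vartheta_K(x)=K\langle Kx\rangle^{-4}$ and $\zeta_K=K^{-1/2}\vartheta_K*|z_K|$. Estimating the convolution kernels gives
$$|\partial^jg_K|\lesssim K^j\gamma_K\zeta_K\tag{10}$$
for $j\ge0$, and also for $j=-1$ if $K\ge2$. Here
$$\gamma_K=\begin{cases}\min\{(K/\lambda)^{1/2},(\lambda/K)^{3/2}\}&\text{for }T_\lambda^+,\\ \min\{(K/\lambda)^{3/2},(\lambda/K)^{1/2}\}&\text{for }T_\lambda^-.\end{cases}$$
For either sign,
$$\sum_\lambda\gamma_K\gamma_M\lesssim(M/K)^{1/2}\qquad(M\le K).\tag{11}$$
Schur's test then gives
$$\sum_{\lambda,\pm}\int\rho\,|T^\pm_\lambda w|^2\lesssim\|w\|_{-1/2}^2.\tag{12}$$

Let $\Omega(y)=5+4\operatorname{sgn}(y)|y|^{1/4}$ for $|y|\le1$, and $\Omega(y)=\Omega(\operatorname{sgn}y)|y|^{-1/8}$ for $|y|>1$. Fix a nonnegative Schwartz function of integral one with Fourier support in $[-1,1]$. Let $\omega_\lambda$ be its convolution with $\lambda^{-1/4}\Omega(\cdot/\lambda^2)$. With $s_\lambda(x)=\lambda\langle x\rangle^{-1/2}$, we have
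$$\omega_\lambda\approx\rho(1+s_\lambda)^{-1/4},\qquad|\partial^j\omega_\lambda|\lesssim_j\rho,$$
$$\lambda^2\omega_\lambda'\ge c\rho\min(s_\lambda^2,s_\lambda^{5/4})-C\rho\min(s_\lambda^2,1).\tag{13}$$
To check (13) before convolution, distinguish $|x|\le\lambda^2$ from $|x|>\lambda^2$. Each comparison weight $w$ in these formulas satisfies $w(x)\lesssim\langle x-y\rangle^2w(y)$, uniformly in $\lambda$. Hence the bounds survive convolution. For the same reason, convolution with $\vartheta_K$ is uniformly bounded on each $L^2(w)$.

Define
$$E=\sum_{\lambda,\pm}\int\omega_\lambda g^2,\qquad\mathcal N_p=\sum_K\int\rho(1+s_K)^p\zeta_K^2.$$
Inverting $T_K^+$ at frequency $K$ gives
$$\zeta_K\lesssim\vartheta_K*|T_K^+z|,\qquad\text{and}\qquad\zeta_K\lesssim K^{-1}\vartheta_K*|\partial T_K^+z|\ \text{ if }K\ge2.\tag{14}$$
Consequently,
$$\|z\|_{-1}^2\lesssim\mathcal N_{-1/4}\lesssim E,\qquad\mathcal N_0\approx\|z\|_{-1/2}^2.\tag{15}$$

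**Step 2: Kato smoothing.** The Airy term contributes
$$\sum_{\lambda,\pm}\int\big(-3\omega_\lambda'(g')^2+\omega_\lambda'''g^2\big)$$
to the drift of $E$. The terms with $\omega_\lambda'''$ are $O(\mathcal N_0)$ by (12). By (14), the positive term in (13) contributes at most $-c\mathcal N_{5/4}+C\mathcal N_0$.

For the negative term in (13), the bound (10) and Cauchy–Schwarz give
$$\lambda^{-2}|g'|^2\lesssim s_\lambda^{-1}\Big(\sum_Ks_K^{1/2}\zeta_K\Big)^2\lesssim s_\lambda^{-1}\sum_K(1+s_K)^{9/8}\zeta_K^2.$$
Since $\sum_\lambda\min(s_\lambda,s_\lambda^{-1})\lesssim1$, the total Airy contribution is at most
$$-c\mathcal N_{5/4}+C\mathcal N_{9/8}.\tag{16}$$

**Step 3: the other terms in $dE$.** By (12), the Itô correction is $O(\|\Sigma\|_0^2)$. In the terms containing $h_1$ or $h_2$, only comparable frequencies interact, because $\omega_\lambda$ has Fourier support in $[-1,1]$. These terms are therefore bounded by a constant times
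$$\|z\|_{-1/2}\|h_1\|_0+\|z\|_{1/2}\|h_2\|_{-3/2}.$$
By (9), all of this is $O(\mathcal N_0+\eta)$.

Write $V=V(u)$ and $y=(\lambda^2-\partial^2)^{-1}z$. Integration by parts, with $2\lambda y'z=\big((T_\lambda^+z)^2-(T_\lambda^-z)^2\big)'$, gives
$$2\sum_\pm\int\omega_\lambda\,T^\pm_\lambda z\,T^\pm_\lambda(Vz)'=\sum_\pm\pm\int(\omega_\lambda V)'(T^\pm_\lambda z)^2-2\int\omega_\lambda'\,T_\lambda^+z\,T_\lambda^+(Vz).$$
By (7) and (12), the terms containing $\omega_\lambda'$ sum to $O(\mathcal N_0)$. There remains
$$\mathcal T=\sum_{\lambda,\pm}\sum_{M\le K}\sum_L\pm(2-\delta_{MK})\int\omega_\lambda\,(\mathbf c\cdot u_L')\,g_Kg_M,\qquad\mathbf c=\nabla V(u).$$
Note that $\mathbf c$ is an affine function of $u$.

**Step 4: the high–low interactions.** Put
$$\alpha_K(x)^2=K^{-1}+K\int\vartheta_K(x-y)|u(x)-u(y)|^2dy.$$
Since $\sum_KK\vartheta_K(h)\lesssim h^{-2}$, we have $\sum_K\alpha_K(x)^2\lesssim1$ for every $x$. Cauchy–Schwarz gives
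$$|(1-S_K)u|\lesssim K^{-1/2}\alpha_K,\quad|\partial^ju_K|\lesssim K^{j-1/2}\alpha_K,\quad|\partial^{j+1}S_Ku|\lesssim K^{j+1/2}\alpha_K\tag{17}$$
for $j\ge0$. The first and third bounds also hold for $\mathbf c$.

If $L\ge32K$, the Fourier supports allow us to replace $\mathbf c$ by $(1-S_{L/8})\mathbf c$. Since $\sum_L\alpha_{L/8}\alpha_L\lesssim1$, these terms sum to $O(\mathcal N_0)$ by (10) and (11).

For $L\le16K$, put $\nu=\min(L,M)$. Call a term *acceptable* if its integrand is bounded by a constant times
$$\rho\,(L/\nu)^{1/2}\alpha_\nu\alpha_L\,\gamma_K\gamma_M\,\zeta_K\zeta_M.$$
Acceptable terms sum to $O(\mathcal N_0)$. Indeed, $\tilde\alpha_K=\sum_{L\le16K}(L/K)^{1/2}\alpha_L$ is also bounded in $\ell^2$, pointwise in $x$. Sum in $\lambda$ using (11), and separate $L\le M$ from $L>M$. The result is at most a constant times
$$\rho\sum_{M\le K}(M/K)^{1/2}\zeta_K\zeta_M+\rho\Big(\sum_M\alpha_M\zeta_M\Big)\Big(\sum_K\tilde\alpha_K\zeta_K\Big)\lesssim\rho\sum_K\zeta_K^2.$$

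The terms with $M=1$ are acceptable, because $\alpha_1\ge1$. By (17), so are the terms in which $\mathbf c$ is replaced by $(1-S_\nu)\mathbf c$. Thus
$$\mathcal T=\sum{}^*\int\omega_\lambda(S_\nu\mathbf c\cdot u_L')\,g_Kg_M+O(\mathcal N_0).\tag{18}$$
Here $\sum^*$ runs over $\lambda$, both signs, $2\le M\le K$ and $L\le16K$, and it includes the coefficients $\pm(2-\delta_{MK})$.

**Step 5: a normal form.** Define
$$\mathcal B=\frac13\sum{}^*\int\omega_\lambda(S_\nu\mathbf c\cdot u_L)\,\partial^{-1}g_K\,\partial^{-1}g_M.$$
This is a multilinear form in $(\mathbf c,u,z,z)$. By (10) and (11),
$$|\mathcal B(\mathbf c,u,z,\tilde z)|\lesssim\sum_{M\le K}\sum_{L\le16K}K^{-2}M^{-1}\|S_\nu\mathbf c\|_\infty\|u_L\|_\infty\|z_K\|_0\|\tilde z_M\|_0.\tag{19}$$
There are $O(\log 2K)$ values of $L$, and of $M$, for each $K$. Hence
$$|\mathcal B(\mathbf c,u,z,\tilde z)|\lesssim\|\mathbf c\|_\infty\|u\|_\infty\|z\|_{s}\|\tilde z\|_{-2-s},\qquad s\in\{-\tfrac32,-1,-\tfrac12\}.\tag{20}$$
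By (15), we can choose $\epsilon_0$ so that $|\mathcal B|\le E/2$.

If $f_1,f_2,f_3$ solve the Airy equation, then
$$\begin{aligned}\frac d{dt}\int wf_1f_2f_3={}&-3\int wf_1'f_2'f_3'-3\int w'(f_1'f_2'f_3+f_1'f_2f_3'+f_1f_2'f_3')\\&+\int(w_t+w''')f_1f_2f_3.\end{aligned}\tag{21}$$
We use this identity for the Airy part of $d\mathcal B$, with $w=\omega_\lambda S_\nu\mathbf c$ and $(f_1,f_2,f_3)=(u_L,\partial^{-1}g_K,\partial^{-1}g_M)$. The drift of $\mathcal B$ consists of the following terms.

1. The first term of (21) cancels the sum in (18).

2. The second term is acceptable. We have $|w'|\lesssim\rho\nu^{1/2}\alpha_\nu$, the bracket is $O\big(L^{-1/2}\alpha_L(1+L/M)\gamma_K\gamma_M\zeta_K\zeta_M\big)$, and $1+L/M\le2L/\nu$.

3. In the third term, the Airy part of $w_t+w'''$ is $[\partial^3,\omega_\lambda]S_\nu\mathbf c=O(\rho\nu^{3/2})$, while $|u_L|\lesssim L^{-1/2}$. So (19) applies with the product of the two supremum norms replaced by $K$. The total is $O(\mathcal N_0)$, since $\sum_{M\le K}(KM)^{-1/2}\log2K<\infty$.

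4. The terms in which $F$ enters through $d\mathbf c$ or $du$ obey the same bound, by (8).

5. The terms in which one $z$ is replaced by $(Vz)'+h_1+h_2$ are $O(\mathcal N_0+\eta)$, by (20), (7) and (9).

6. Each Itô correction has two of the four arguments replaced by noise kernels, paired in $L^2_y$. The convolution estimates behind (19) also hold for $L^2_y$-valued functions. By (20) with $s=-1$ and (8), these corrections are $O(\|z\|_{-1}^2+\|\Sigma\|_0^2)$.

Altogether, the drift of $E+\mathcal B$ is at most $-c\mathcal N_{5/4}+C\mathcal N_{9/8}+C\eta$. For every $\delta>0$ we have $\mathcal N_{9/8}\le\delta\mathcal N_{5/4}+C_\delta\mathcal N_{-1/4}$. By (15), the drift is therefore at most $C(E+\mathcal B+\eta)$. Localize the martingale, take expectations, and apply the lemmas of Gronwall and Fatou. ∎

## 4. Bounds on a large window

Let $R$ be a large dyadic number and put $\kappa^3=\Lambda\log R$, with $\Lambda$ to be chosen. Replace $q$ by
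$$\kappa^{-2}q(\kappa^{-3}t,\kappa^{-1}x).$$
This turns the Gardner parameter $\kappa$ into $1$, and the noise strength into $\sigma\kappa^{-3}$, which is at most $1$ for large $R$. We keep the notation $q,\sigma,W$. Condition (2) becomes
$$\mathbb E\,e^{\langle q(t),\psi\rangle}\le Ae^{A'\|\psi\|_{L^2}^2},\qquad A'=\frac A{\Lambda\log R},\qquad t\le\kappa^3T.\tag{22}$$

Take $J=(-3R,3R)$, and let $\phi$ be a translate of a fixed bump function, supported in $(-3R,-3R+1)$. If $\|r\|_{L^2(I)}\le1/4$ for every unit interval $I\subset J$, then (3) gives
$$|G_r(x,y)|\lesssim e^{-|x-y|},\qquad e_r(x)\lesssim e^{-(x+3R)}.\tag{23}$$
In particular, $G_r$ is bounded in $L^\infty_xL^2_y$.

Let $[w]_\beta$ be the Hölder seminorm on $J$ over distances at most one, and put $\|w\|_{C^\beta}=\|w\|_\infty+[w]_\beta$. Define
$$\mathcal Q_Rw(x)^2=\int_{R^{-2}\le|h|\le1}\frac{|w(x+h)-w(x)|^2}{h^2}\,dh,\qquad|w|_R=\sup_{|x|\le5R/2}\mathcal Q_Rw(x).$$
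Note that $|w|_R\lesssim R\|w\|_\infty$.

**Lemma 5.** Fix $\sigma$, $T$, $A$, $\beta\in[2/5,1/2)$ and $\epsilon\in(0,1/4)$. There are $\Lambda,\theta>0$ with the following property. Let $q$ be a solution satisfying (2), or an approximation $q^n$ with $n>3R$ satisfying (2) for $\psi$ supported in $(-n,n)$. After rescaling, with probability $1-o(1)$ as $R\to\infty$, we have $q(t)|_J\in\mathcal U$ and
$$\|r(t)\|_{C^\beta}+|r(t)|_R\le\epsilon,\qquad\|r(t)-r(s)\|_{C^\beta}\le R|t-s|^\theta\tag{24}$$
for all $s,t\le\kappa^3T$. The $o(1)$ is uniform in $q$.

*Proof.* **Step 1: a fixed time.** Let $B'=q(t)$. In estimating $B$ we may first mollify $q(t)$, which preserves (22), and then use lower semicontinuity.

Apply (22) to increments of $B$ over dyadic intervals. For $m^2\ge A'$, chaining gives
$$\mathbb P([B]_\beta>m)\lesssim R\sum_{j\ge0}2^je^{-cm^22^{j(1-2\beta)}/A'}\lesssim Re^{-cm^2/A'}.\tag{25}$$
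The same holds for a fixed $\beta'\in(\beta,1/2)$. In particular, $\mathbb E[B]_{\beta'}^p\lesssim_pR$.

For fixed $x$, write $\mathcal Q_RB(x)=\|Hq\|$. Here $Hq(h)=h^{-1}\int_x^{x+h}q$, and the norm is that of $L^2(R^{-2}\le|h|\le1)$. Hardy's inequality gives $\|H\|\le2$, and $\|H\|_{\rm HS}^2=4\log R$.

If $\Xi$ is an independent white noise, then $e^{\|w\|^2/2}=\mathbb E_\Xi e^{\langle w,\Xi\rangle}$. Combining this with (22) gives
$$\mathbb E\exp\frac{\|Hq\|^2}{32A'}\le A\det(1-HH^*/8)^{-1/2}\le AR^{1/2}.$$
Apply this on a grid of mesh $R^{-3}$. If $[B]_\beta\le\delta$, moving $x$ by at most $R^{-3}$ changes $\mathcal Q_RB(x)$ by $O(\delta R^{1-3\beta})=O(\delta)$. Hence, for fixed $\delta>0$ and large $R$,
$$\mathbb P\big([B]_\beta+|B|_R>C\delta\big)\lesssim R^{5-c\delta^2\Lambda/A}.\tag{26}$$

Outside this event, integration by parts in (3) gives $\|G_0q\|_\infty\lesssim\delta$. For small $\delta$, the contraction principle solves $r=G_0q-G_0(r^2)$ with $\|r\|_\infty\lesssim\delta$. Then $q=\mathcal Mr$, and $r-B$ has Lipschitz constant $O(\delta)$. Fix $\delta$ so small that this implies
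$$\|r\|_{C^\beta}+|r|_R\le\epsilon/2.\tag{27}$$

**Step 2: continuity in time.** The image under $\mathcal M$ of $\{r:\sup_I\|r\|_{L^2(I)}\le1/4\}$ is a closed subset of $\mathcal U$. Let $\tau$ be the exit time from this set, capped at $\kappa^3T$.

Put $Z=1+[B]_{\beta'}$. Up to time $\tau$, the identity $(r-B)'=-2r-r^2$ gives first $\|r\|_\infty\lesssim Z$ and then $\|r\|_{C^{\beta'}}\lesssim Z^2$. On each unit interval $I$, the drift in (5) or (6) is therefore $O(Z^3)$ in $H^{-3}(I)$. By (23) and the Burkholder–Davis–Gundy inequality,
$$\mathbb E\big[1_{t\le\tau}\|r(t)-r(s)\|_{H^{-3}(I)}^p\big]\lesssim_pR\,|t-s|^{p/2},\qquad0<t-s\le1.$$
For some $\theta>0$ depending only on $\beta$ and $\beta'$, we have
$$\|w\|_{C^\beta(I)}\lesssim\|w\|_{H^{-3}(I)}^{4\theta}\|w\|_{C^{\beta'}(I)}^{1-4\theta}.$$
Apply Hölder's inequality and sum over $O(R)$ unit intervals. This gives
$$\mathbb E\big[1_{t\le\tau}\|r(t)-r(s)\|_{C^\beta}^p\big]\lesssim_pR^2|t-s|^{2\theta p}.$$
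Take $p>\max(3,2/\theta)$. The Garsia–Rodemich–Rumsey inequality now gives the second bound in (24) on $[0,\tau]$, outside an event of probability $O(R^{2-p}\kappa^3T)$.

**Step 3: all times.** Take a time grid of mesh $R^{-3/\theta}$ containing $0$. By (26), if $\Lambda$ is large, then (27) holds at all grid times with probability $1-o(1)$.

Each $r(t)$ with $t\le\tau$ is within $R^{-2}$ in $C^\beta$ of its value at the preceding grid time. This proves the first bound in (24) on $[0,\tau]$. Since $\epsilon<1/4$, no exit can occur at time $\tau$. Thus $\tau=\kappa^3T$. ∎

## 5. Pathwise uniqueness

Let $q_1,q_2$ be as in Theorem 1(b). Fix $T$ and a common constant $A$. Apply Lemma 5 with $\beta=2/5$ and with $\epsilon$ a small multiple of $\epsilon_0$. This fixes $\Lambda$.

Suppose that $q_1(t_0)=q_2(t_0)$ almost surely, for some deterministic $t_0<T$. We show that equality persists, within $[0,T]$, for a time $t_*>0$ independent of $t_0$. Iteration and continuity then prove (b).

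Rescale as in Section 4. Let $\tau$ be the first time at which either $q_i$ leaves the closed subset of $\mathcal U$ defined by the first bound in (24). Then $\mathbb P(\tau<\kappa^3T)\to0$. We work from time $\kappa^3t_0$, on the event $\{\tau>\kappa^3t_0\}$. Put
$$\ell=R^{1/4},\qquad\chi_\ell=\chi(\cdot/\ell),\qquad\chi_R=\chi(\cdot/R),\qquad r=(r_1,r_2),\qquad\Delta=r_1-r_2,$$
$$u=S_R(\chi_Rr),\qquad w=\chi_\ell\Delta,\qquad z=S_Rw.$$
We verify the hypotheses of Proposition 4 with $\eta=\ell^{-1/8}$ and an absolute constant $C_0$.

For every bounded function $y$,
$$\|S_Ry\|_X\lesssim\|y\|_\infty+\|\mathcal Q_Ry\|_\infty,\qquad\|S_Ry\|_{1/2}^2\lesssim\int\rho\,\big(y^2+(\mathcal Q_Ry)^2\big).\tag{28}$$
To see this, use Minkowski's inequality for increments with $R^{-2}\le|h|\le1$, and Bernstein's inequality for $|h|<R^{-2}$. Increments with $|h|>1$ are controlled by the size of $y$. We also use the identity
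$$[\partial^3,\chi]y=3(\chi'y)''-3(\chi''y)'+\chi'''y.\tag{29}$$

**Condition (8).** The bound on $\|u\|_X$ follows from (28). Componentwise,
$$F_i=S_R\Big([\partial^3,\chi_R]r_i+\chi_R\big(f(r_i)'-m_{r_i}e_{r_i}-\sigma^2G_{r_i}k_{r_i}\big)\Big),\qquad\Gamma_i=\sigma S_R\chi_RG_{r_i}.$$
We have $|m_{r_i}|\lesssim1$. By (23) and (29),
$$\|S_KF\|_\infty\lesssim\min(K,R)^2/R+K\lesssim K,\qquad\|\Gamma\|_{L^\infty_xL^2_y}\lesssim1.$$

**Condition (9).** Subtracting the two equations gives
$$\Sigma=\sigma S_R\chi_\ell(G_{r_1}-G_{r_2}),\qquad h_1=-\sigma^2S_R\chi_\ell(G_{r_1}k_{r_1}-G_{r_2}k_{r_2}),$$
$$h_2=S_R\Big([\partial^3,\chi_\ell]\Delta-\chi_\ell'V(r)\Delta-\chi_\ell(m_{r_1}e_{r_1}-m_{r_2}e_{r_2})\Big)+\partial\Big(S_R(V(r)w)-V(u)z\Big).$$
By (28), $\|z\|_{1/2}\lesssim\ell^{7/16}$. By (23), (28) and (29), the first part of $h_2$ is $O(\ell^{-1}\ell^{7/16})$ in $\|\cdot\|_{-3/2}$. The $C^{2/5}$ bound gives $\|u-\chi_Rr\|_\infty\lesssim R^{-2/5}$, and hence
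$$\|z-w\|_{L^2}+\|S_R(V(r)w)-V(u)z\|_{L^2}\lesssim R^{-2/5}\ell^{1/2}\le\ell^{-1}.\tag{30}$$
Therefore $\|z\|_{1/2}\|h_2\|_{-3/2}\lesssim\ell^{-1/8}$.

Now let $|x|\le2\ell$. The leftmost unit interval of $J$ contributes $O(e^{-R})$ to $G_{r_i}(x,\cdot)$ in $L^2$, and to $G_{r_i}k_{r_i}(x)$. Up to these errors,
$$G_{r_i}(x,y)=1_{y<x}\,e^{-2\int_y^x(1+r_i)},\qquad G_{r_i}k_{r_i}(x)=\iint_{-3R<y'<y<x}e^{-2\int_y^x(1+r_i)-4\int_{y'}^y(1+r_i)}\,dy'dy.$$
The mean value theorem and Cauchy–Schwarz give
$$\|(G_{r_1}-G_{r_2})(x,\cdot)\|_{L^2}^2+|(G_{r_1}k_{r_1}-G_{r_2}k_{r_2})(x)|^2\lesssim e^{-R}+\int_{-3R}^xe^{-(x-y)}\Big|\int_y^x\Delta\Big|^2dy.$$
Moreover,
$$\chi_\ell(x)\int_y^x\Delta=\int_y^xw+O(|x-y|^2/\ell),\qquad\int\rho(x)\Big|\int_{x-h}^xw\Big|^2dx\lesssim\langle h\rangle^3\|w\|_{-1}^2.$$
For the second bound, write $w$ as the sum of an $L^2(\rho)$ function and the derivative of one. Together with (30), these estimates yield
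$$\|h_1\|_0^2+\|\Sigma\|_0^2\lesssim\|z\|_{-1}^2+\ell^{-1}.$$

**Conclusion.** Let $C$ be the constant of Proposition 4, and put $t_*=1/(64C\Lambda)$. For $t_0\le t\le\min(t_0+t_*,T)$, the proposition and (30) give
$$\mathbb E\big[1_{\tau\ge\kappa^3T}\|w(\kappa^3t)\|_{-1}^2\big]\lesssim e^{C\kappa^3t_*}\ell^{-1/8}=R^{1/64}R^{-1/32}=R^{-1/64}.$$
Interpolate with the $C^{2/5}$ bound. For some $c>0$, with probability $1-o(1)$, we obtain $|\Delta(\kappa^3t,x)|\le R^{-c}$ for all $|x|\le\log R$.

The difference of the rescaled solutions is $\Delta'+(2+r_1+r_2)\Delta$. In the original variables it follows that, for each $\psi\in C_c^\infty$,
$$|\langle q_1(t)-q_2(t),\psi\rangle|\lesssim_\psi\kappa^2R^{-c}$$
with probability $1-o(1)$. Letting $R\to\infty$ gives $q_1(t)=q_2(t)$ almost surely. This proves (b). ∎

## 6. Existence, convergence and continuity

Let $\mathcal X=C([0,\infty);H^{-3/4}_{\rm loc})$. We use two standard facts.

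- A sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further subsequence whose joint laws converge to a measure on the diagonal [GK, Lemma 1.1].
- Suppose that Wiener processes converge in probability, locally uniformly in time. Suppose that adapted integrands converge in probability in $L^2_t$, with values in the Hilbert–Schmidt operators. Then the stochastic integrals converge in probability in $L^2_t$ [DGT, Lemma 2.1].

**Tightness.** By Lemma 3, Lemma 5 applies uniformly to the $q^n$ with $n>3R$. The embedding $C^{2/5}(J)\subset H^{1/4}(J)$ is compact. So (24) confines $\mathcal Mr$ to a compact subset of $C([0,\kappa^3T];H^{-3/4}(J))$. In the original variables, the windows $\kappa^{-1}J$ exhaust $\mathbb R$. For each $R$, only finitely many $n$ are excluded. Hence $(q^n)$ is tight in $\mathcal X$.

**Limit points are solutions.** Take two subsequences. After passing to a further subsequence and a Skorokhod representation, they converge almost surely, jointly with the data and noises, to some $(q_1,q_2,q_0,W)$.

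Independence of the future noise increments from the past is preserved in the limit. Thus $W$ is a Wiener process for the joint filtration. Both $q_i$ start from $q_0$, and both satisfy the bound of Lemma 3 by Fatou's lemma.

Fix $(J,\kappa,\phi)$ and $m\geq1$. Define $\widehat G(q)=\chi(\|r\|_{L^2}/m)\,G_r$ if $q=\mathcal Mr\in\mathcal U$, and $\widehat G(q)=0$ otherwise. By the closedness property in Section 2, $\widehat G$ is bounded and continuous from $H^{-1}(J)$ to the Hilbert–Schmidt operators. With $b^{-1}$ the generalized inverse,
$$\int_0^t\widehat G(q^n(s))\,dW(b(s))=\int_0^{b(t)}\widehat G\big(q^n(b^{-1}(s))\big)\,dW(s).$$
The last integrand is adapted, and $|b^{-1}(s)-s|\le1/n$. These integrals therefore converge to $\int_0^t\widehat G(q_i)\,dW$.

Consider the event that $q_i$ stays in $\mathcal U$ with $\|r_i\|_{L^2}<m$ throughout $[0,t]$. On this event the approximations eventually do the same, and their Gardner transforms converge in $C([0,t];L^4(J))$. The drift terms in (6) then converge to those in (5), because $\dot b\rightharpoonup1$. Letting $m\to\infty$ shows that $q_i$ is a solution.

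**Conclusion.** By (b), $q_1=q_2$. Hence $q^n$ converges in probability on the original probability space. The limit is adapted to $(q_0,W)$, and the preceding argument shows that it is a solution.

The limit inherits the bound of Lemma 3 and, when $v=0$, the white-noise law. Lemma 5 gives the regularity of its primitive. This proves (a) and the first part of (c).

If $v_j\to v$ in $L^2$, the corresponding solutions satisfy (2) uniformly in $j$. The same argument, with (5) in place of (6), shows that they converge in probability to the solution for $v$. This completes (c). ∎

## 7. The nonlinearity

We prove (d) by the commutator argument of Constantin, E and Titi [CET]. Fix $T$ and $\psi$. By Lemma 5, we can choose $(J,\kappa,\phi)$ with $\operatorname{supp}\psi\subset J$ so that $r$ is bounded in $C^{2/5}(J)$ up to a stopping time. This stopping time equals $T$ with probability as close to one as we wish, so it suffices to work before it.

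A subscript $\delta$ denotes mollification in $x$. Near $\operatorname{supp}\psi$, the Hölder bound and Taylor's formula give
$$r_\delta'=O(\delta^{-3/5}),\qquad(r^2)_\delta-r_\delta^2=O(\delta^{4/5}),\qquad c_\delta:=f(r)_\delta-f(r_\delta)=O(\delta^{4/5}).$$
Put $\tilde q_\delta=r_\delta'+2\kappa r_\delta+r_\delta^2$. Then
$$\tilde q_\delta-q_\delta=O(\delta^{4/5}),\qquad\tilde q_\delta^{\,2}-q_\delta^2=O(\delta^{1/5}).\tag{31}$$
Mollify (5), and apply Itô's formula and (4). This gives
$$\begin{aligned}d\tilde q_\delta={}&\big(-\tilde q_\delta'''+3(\tilde q_\delta^{\,2})'\big)dt+D_{r_\delta}\big(c_\delta'-m_r(e_r)_\delta\big)dt\\&+\sigma^2\Big(\int(G_r)_\delta(\cdot,y)^2dy-D_{r_\delta}(G_rk_r)_\delta\Big)dt+\sigma D_{r_\delta}(G_r)_\delta\,dW.\end{aligned}$$
Test against $\psi$. The function $D_{r_\delta}^*\psi$ converges uniformly to $D_r^*\psi$, and its derivative is $O(\delta^{-3/5})$. As $\delta\to0$:

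- The term containing $c_\delta'$ is $O(\delta^{1/5})$.
- The term containing $m_r$ tends to zero, since $D_re_r=0$.
- The bracket multiplying $\sigma^2$ tends to $k_r-D_rG_rk_r=0$.
- The stochastic integrand tends to $\sigma G_r^*D_r^*\psi=\sigma\psi$ in $L^2$.

All these quantities are uniformly bounded before the stopping time. Dominated convergence, Doob's inequality and (31) prove (d). This completes the proof of Theorem 1. ∎
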